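\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Setup}[theorem]{Setup}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
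\newcommand{\cT}{\mathcal{T}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\Dqc}{\mathrm{D}_{\mathrm{qc}}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\vect}{\mathrm{vect}}
\newcommand{\ii}{\mathfrak{i}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title[Ulrich sheaves over skew fields]{Ulrich sheaves over skew fields and small Cohen--Macaulay modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J60 (Primary); 13C14, 14F08, 16K40 (Secondary)}
\keywords{Ulrich sheaves, Small Cohen--Macaulay modules, Skew fields, Stability conditions}

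\begin{abstract}
The existence problem for Ulrich sheaves and Hochster's small Cohen--Macaulay conjecture were recently answered in the negative, by complex surfaces and the cones over them. We prove that in these dimensions, the projective and graded problems have a positive answer once the scalars may be extended to a skew field. Every embedded integral projective surface carries an Ulrich sheaf of rank two over a skew field, and every three-dimensional graded ring has a small Cohen--Macaulay module over a skew field.

The proof goes through a version of Faltings' cohomological criterion for semistability, valid over a skew field for every rational Bridgeland stability condition on a smooth projective variety. As a consequence, Bogomolov's inequality fails over skew fields.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Motivated by determinantal formulas for Chow forms, Eisenbud and Schreyer \cite{ESW} ask whether every projective variety $X\subset\PP^N$ supports an \emph{Ulrich sheaf}, that is, a non-zero coherent sheaf whose direct image under a finite linear projection $X\to \PP^{\dim X}$ is a trivial bundle. Such a sheaf gives a maximal Cohen--Macaulay module on the cone over $X$. The question is therefore a strong graded form of Hochster's conjecture \cite{Ho} that every complete local domain has a finitely generated (or \emph{small}) maximal Cohen--Macaulay module.

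Ulrich sheaves exist on curves \cite{ESW}, on complete intersections \cite{HUB}, on smooth surfaces with a sufficiently large multiple of a given polarization \cite{CH}, and on surfaces in positive characteristic \cite{Pi}. Over $\CC$, however, both problems have a negative answer. Following an observation of Beauville, Anghel \cite{An1} uses Bogomolov's inequality to show that a smooth polarized surface $(X,H)$ has no Ulrich bundle if
\begin{equation}\label{eq:obstruction}
H^2<\tau(X)\coloneqq K_X^2-8\chi(\cO_X),
\end{equation}
and he finds surfaces with this property. Their section rings have no graded maximal Cohen--Macaulay module \cite{An2}, and the completions of such rings give counterexamples to Hochster's conjecture \cite{Ch,OAI}. We refer to \cite{An3} for a survey. Two standard substitutes, weakly Ulrich bundles and lim Cohen--Macaulay sequences, can also fail to exist \cite{GL,AC}.

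On the other hand, both problems make sense with noncommutative scalars. If a graded ring $R$ is finite over $S=\CC[x_1,\dots,x_n]$, then a graded maximal Cohen--Macaulay $R$-module is free over $S$, so it is given by a homomorphism of $S$-algebras
\[R\to \Mat_N(\CC[x_1,\dots,x_n]).\]
Ulrich modules correspond in this way to matrix representations of a generalized Clifford algebra \cite{VdB,KL}. Nothing is gained by replacing $\CC$ on the right with a larger commutative field. In this paper, we replace it with a \emph{skew field} $D$, the variables $x_i$ remaining central. We obtain the following results.

\begin{itemize}
\item Every polarized surface has an Ulrich sheaf of rank two over a skew field.
\item Every three-dimensional graded ring has a small Cohen--Macaulay module over a skew field.
\item For a rational stability condition in any dimension, the semistable objects of a given phase are detected by the vanishing of cohomology against a single object defined over a skew field.
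\end{itemize}

Bogomolov's inequality, which is the obstruction over $\CC$, is also the main geometric input to our construction: it provides the stability condition from which $D$ is built.

\subsection{Ulrich sheaves}

We work over $\CC$, and a skew field means a division $\CC$-algebra. A \emph{coherent $D$-sheaf} on $X$ is a quasi-coherent sheaf with a right action of $D$ that is locally finitely generated over $\cO_X\otimes_\CC D$. Ulrich sheaves, vector bundles, and Chern classes are defined in this setting in Section \ref{subsec:D-sheaves}. Our main result is:

\begin{theorem}[{Theorems \ref{thm:ulrich} and \ref{thm:smooth}}]\label{thm:intro-1}
Let $X$ be an integral projective surface and $H$ an ample basepoint-free Cartier divisor. Set $d=H^2$.
\begin{enumerate}[(a)]
\item There exist a skew field $D$ and an Ulrich $D$-sheaf $U$ of rank two on $(X,H)$. For every finite morphism $\pi\colon X\to\PP^2$ with $\pi^*\cO(1)=\cO_X(H)$, we have
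\[\pi_*U\cong \cO_{\PP^2}\otimes_\CC D^{\oplus 2d}.\]
\item If $X$ is smooth, then $U$ can be chosen to be a vector bundle with $c_1(U)=K_X+3H$ and discriminant $\Delta(U)=d-\tau(X)$.
\item If $X$ is smooth and $(K_X+H).C$ is even for every divisor $C$, then $(X,H)$ also has an Ulrich bundle of rank one over a skew field.
\end{enumerate}
\end{theorem}

The bundle in (b) has the numerical invariants of a special Ulrich bundle in the sense of \cite{ESW}. Over $\CC$, Coskun and Huizenga \cite{CH} construct Ulrich bundles of rank two after replacing $H$ by a large multiple. Theorem \ref{thm:intro-1} applies to $H$ itself. The bound on the rank is new even for surfaces that do have Ulrich bundles over $\CC$: a general surface of degree at least $16$ in $\PP^3$ has no special Ulrich bundle of rank two \cite{Be}.

\begin{remark}
When \eqref{eq:obstruction} holds, the skew field $D$ must have infinite dimension over its center (Corollary \ref{cor:infinite}). In Example \ref{ex:quadrangle}, we obtain a vector bundle of rank one with $\Delta=-686$. Thus Bogomolov's inequality fails over skew fields already in rank one.
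\end{remark}

\subsection{Small Cohen--Macaulay modules}

By a theorem of Hartshorne, Hochster, and Peskine--Szpiro, a three-dimensional graded domain over a perfect field of positive characteristic has a graded maximal Cohen--Macaulay module (see \cite{Ho}). This is false over $\CC$ by \cite{An2}. Over skew fields, it holds again.

\begin{theorem}[{Theorem \ref{thm:mcm}}]\label{thm:intro-2}
Let $R=\bigoplus_{t\geq0}R_t$ be a finitely generated graded algebra of dimension three with $R_0=\CC$, and let $x_1,x_2,x_3$ be a homogeneous system of parameters. Then there exist a skew field $D$ and a non-zero graded $R\otimes_\CC D$-module that is free of finite rank over $D[x_1,x_2,x_3]$. In particular, the completion $\widehat R$ admits a homomorphism of $\CC[[x_1,x_2,x_3]]$-algebras
\[\widehat R\to \Mat_N(D[[x_1,x_2,x_3]])\]
for some $N\geq 1$.
\end{theorem}

This applies to the counterexamples to Hochster's conjecture in \cite{Ch,OAI}, which are completions of three-dimensional graded rings.

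\subsection{A cohomological criterion for semistability}

Faltings \cite{Fa} proves that a vector bundle $E$ on a curve is semistable if and only if $\rH^*(E\otimes U)=0$ for some non-zero vector bundle $U$. Criteria of a related kind for Gieseker semistable sheaves in higher dimension are given in \cite{AK,HP}. We deduce Theorem \ref{thm:intro-1} from the following statement about Bridgeland stability.

\begin{theorem}[{Theorem \ref{thm:faltings}, simplified version}]\label{thm:intro-3}
Let $X$ be a smooth projective variety and $\sigma=(Z,\cP)$ a stability condition on $\Db(X)$ whose central charge is defined over $\QQ[\ii]$. Fix $\phi\in(0,1]$ with $\cP(\phi)\neq0$. Then there exist a skew field $D$ and an object $U\in\Dqc(X)$ with an action of $D$ such that
\begin{enumerate}[(a)]
\item $\rH^*(X,E\otimes U)$ is finite-dimensional over $D$ for every $E\in \Db(X)$, and
\item a non-zero object $E\in\cP(0,1]$ is $\sigma$-semistable of phase $\phi$ if and only if $\rH^*(X,E\otimes U)=0$.
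\end{enumerate}
\end{theorem}

In fact, each $\dim_D\rH^i(X,E\otimes U)$ is computed from the Harder--Narasimhan filtration of $E$. Numerical functions of this type were introduced on surfaces by Lahoz and Rojas \cite{LR}, who identify them with cohomological rank functions when $X$ is an abelian surface. Theorem \ref{thm:faltings} realizes such numbers as dimensions of cohomology groups on an arbitrary $X$.

\begin{remark}
The principle that integer-valued rank functions come from skew fields and simple Artinian rings is due to Cohn, Malcolmson \cite{Ma}, and Schofield \cite[Chapter 7]{Sc}. Its relation to endofinite modules and to triangulated categories is developed in \cite{CB,Kr2,CL}. Our Proposition \ref{prop:skew-field} is a form of Schofield's theorem for abelian categories. Since we need the exact dimensions, we include a short proof by tilting.
\end{remark}

\subsection*{Further questions}

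Our results concern the skew field versions of the two problems, and only in the lowest dimension where the original versions fail. We leave the following cases open.

\subsubsection*{Higher dimension} We do not know whether every variety of dimension at least three has an Ulrich sheaf over a skew field. Section \ref{sec:skew} works in any dimension. What is missing is a stability condition for which suitable shifts of $\cO_X(-H),\dots,\cO_X(-(\dim X)H)$ are semistable of the same phase.

\subsubsection*{Local rings} Theorem \ref{thm:intro-2} says nothing about three-dimensional local rings that are not completions of graded rings.

\subsubsection*{The skew field} Our $D$ is the endomorphism ring of a simple object in a quotient category. It would be interesting to describe it by generators and relations for the surfaces in \cite{An1}.

\subsection*{Organization}
In Section \ref{sec:pre}, we introduce sheaves with skew field coefficients and recall stability conditions. Section \ref{sec:skew} constructs a skew field from an integer-valued additive function and proves Theorem \ref{thm:faltings}. In Section \ref{sec:line}, we find a stability condition on a surface for which $\cO_X(-H)$ and $\cO_X(-2H)[1]$ are semistable of the same phase (cf.~Proposition \ref{prop:line}). Finally, Section \ref{sec:ulrich} proves the existence theorems and gives examples.

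\section{Preliminaries}\label{sec:pre}

In this section, we fix the terminology and state the known results that we use.

\subsection{Notations and conventions}

\begin{itemize}
\item Schemes, algebras, categories, and functors are over $\CC$. A \emph{skew field} is a division $\CC$-algebra $D$. We write $\vect_D$ for the category of finite-dimensional right $D$-vector spaces.
\item We write $\Db(X)$ for the bounded derived category of coherent sheaves and $\Dqc(X)$ for the unbounded derived category of quasi-coherent sheaves. Tensor products over $\cO_X$ and duals $E^\vee$ are derived. If $X$ is smooth and projective, then $\Dqc(X)$ is compactly generated and $\Db(X)$ is its subcategory of compact objects \cite{Ne}.
\item An \emph{additive function} on an abelian category $\cA$ is a homomorphism $\ell\colon\KK(\cA)\to\ZZ$. It is \emph{non-negative} if $\ell(E)\geq0$ for all $E\in\cA$.
\item On a smooth projective surface, $\Delta=\ch_1^2-2\ch_0\ch_2$ is the discriminant.
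\end{itemize}

\subsection{Sheaves with skew field coefficients}\label{subsec:D-sheaves}

Let $X$ be a projective scheme and $D$ a skew field.

\begin{definition}
A \emph{$D$-object} on $X$ is an object $U\in\Dqc(X)$ with a homomorphism of $\CC$-algebras $D^{\mathrm{op}}\to\End(U)$. It is a \emph{coherent $D$-sheaf} (resp.~a \emph{vector bundle}) if $U$ is a sheaf and $X$ is covered by affine open subsets $V$ such that $U(V)$ is a finitely generated (resp.~finitely generated projective) right module over $\cO_X(V)\otimes_\CC D$.
\end{definition}

For a $D$-object $U$ and a perfect complex $E$, the groups $\rH^i(X,E\otimes U)$ are right $D$-vector spaces. We denote their dimensions by $h^i_D(E\otimes U)$. When their sum is finite, we denote their alternating sum by $\chi_D(E\otimes U)$.

Suppose that $X$ is a smooth surface. We say that $U$ has \emph{Chern character} $\ch(U)\in\QQ\oplus\mathrm{NS}(X)_\QQ\oplus\QQ$ if
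\[\chi_D(E\otimes U)=\int_X\ch(E)\cdot\ch(U)\cdot\td(X)\]
for all $E\in\Db(X)$. This property determines $\ch(U)$, and hence $c_1(U)$ and $\Delta(U)$.

\begin{definition}
Let $X$ be an integral projective surface and $H$ an ample basepoint-free Cartier divisor. A non-zero coherent $D$-sheaf $U$ is \emph{Ulrich} if
\[\rH^*(X,U(-H))=\rH^*(X,U(-2H))=0.\]
Its \emph{rank} is $h^0_D(U)/H^2$.
\end{definition}

If $D$ is commutative, these are the usual notions on $X\times_\CC\Spec D$. The familiar description of Ulrich sheaves on the plane also carries over.

\begin{lemma}\label{lem:plane}
Let $V$ be a $D$-object on $\PP^2$ with $\rH^*(V(-1))=\rH^*(V(-2))=0$.
\begin{enumerate}[(a)]
\item We have $\rH^i(V)\cong\rH^{i+2}(V(-3))$ for all $i$.
\item If $\rH^i(V)=0$ for $i\neq0$, then $V$ is a sheaf and the evaluation map $\cO_{\PP^2}\otimes_\CC\rH^0(V)\to V$ is a $D$-linear isomorphism.
\end{enumerate}
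\end{lemma}

\begin{proof}
Part (a) follows by tensoring $V$ with the Koszul complex
\[0\to\cO(-3)\to\cO(-2)^{\oplus3}\to\cO(-1)^{\oplus3}\to\cO\to0.\]
For (b), recall that cohomology on $\PP^2$ commutes with direct sums. Hence the evaluation map induces an isomorphism on cohomology after twisting by $\cO$, $\cO(-1)$, or $\cO(-2)$. Since $\cO\oplus\cO(1)\oplus\cO(2)$ generates $\Dqc(\PP^2)$, the cone of this map is zero. Thus $V$ is a sheaf, and the evaluation map commutes with all of its endomorphisms.
\end{proof}

\subsection{Stability conditions}

We use stability conditions $\sigma=(Z,\cP)$ in the sense of \cite{Br1}, with central charge $Z$ factoring through a lattice of finite rank. Thus $Z(E)\in\RR_{>0}\cdot e^{\ii\pi\phi}$ for $0\neq E\in\cP(\phi)$, and every object has a Harder--Narasimhan (HN) filtration with semistable factors of decreasing phases. For each $\phi\in\RR$, both $\cP(\phi,\phi+1]$ and $\cP[\phi,\phi+1)$ are hearts of bounded t-structures.

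Let $X$ be a smooth projective surface, $A$ an ample divisor, and $B$ a $\QQ$-divisor. Set $\ch^B\coloneqq e^{-B}\cdot\ch$ and
\[\deg(E)\coloneqq A.\ch_1^B(E).\]
Let $\cT^{A,B}$ consist of the coherent sheaves whose torsion-free quotient has only slope HN factors with $\deg>0$. Let $\cF^{A,B}$ consist of the torsion-free sheaves with only slope HN factors with $\deg\leq0$. Here slope-stability is taken with respect to $A$. This is a torsion pair, with tilted heart
\[\cA^{A,B}\coloneqq\langle\cF^{A,B}[1],\cT^{A,B}\rangle.\]

\begin{theorem}[{\cite{Br2,AB}, see also \cite[Section 6]{MS}}]\label{thm:surface-stab}
For every real number $w>0$, there is a stability condition $(Z,\cP)$ on $\Db(X)$ with $\cP(0,1]=\cA^{A,B}$ and
\[Z=-2\ch_2^B+w\,\ch_0+\ii\deg.\]
\end{theorem}

This is the usual stability condition attached to $B$ and $\omega=(w/A^2)^{1/2}A$, with the real and imaginary parts of the central charge multiplied by positive constants. We will also use Bogomolov's inequality \cite[Theorem 3.4.1]{HL}: every slope-semistable torsion-free sheaf $F$ satisfies
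\begin{equation}\label{eq:bogomolov}
2\rk(F)\,\ch_2^B(F)\leq\ch_1^B(F)^2.
\end{equation}

\section{Additive functions and skew fields}\label{sec:skew}

In this section, we show that every non-negative additive function is the dimension of an exact functor to vector spaces over a skew field. We then apply this to stability conditions.

\subsection{Tilting along an additive function}

We start with two standard constructions.

\begin{lemma}\label{lem:quotient}
Let $\ell$ be a non-negative additive function on an essentially small abelian category $\cB$. The objects with $\ell=0$ form a Serre subcategory. Denote the quotient category by $\overline{\cB}$. Then $\ell$ descends to $\overline\cB$ and is positive on its non-zero objects. In particular, $\overline\cB$ has finite length, and each object with $\ell=1$ is simple in $\overline\cB$.
\end{lemma}

\begin{proof}
In a short exact sequence, $\ell$ vanishes on the middle term if and only if it vanishes on the two outer terms. So we have a Serre subcategory $\cB_0$. The function $\ell$ descends because $\KK(\overline\cB)$ is the cokernel of $\KK(\cB_0)\to\KK(\cB)$. The remaining statements are immediate.
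\end{proof}

\begin{lemma}\label{lem:tilt}
Let $\ell$ be any additive function on an essentially small abelian category $\cA$ of finite length. Define
\begin{align*}
\cT_\ell&\coloneqq\{E\in\cA\colon \ell(Q)\geq0\text{ for all quotients }Q\text{ of }E\},\\
\cF_\ell&\coloneqq\{E\in\cA\colon \ell(F)<0\text{ for all subobjects }0\neq F\subset E\}.
\end{align*}
Then $(\cT_\ell,\cF_\ell)$ is a torsion pair, and $\ell$ is non-negative on the tilted heart $\langle\cF_\ell[1],\cT_\ell\rangle\subset\Db(\cA)$.
\end{lemma}

\begin{proof}
The image of a non-zero map from $\cT_\ell$ to $\cF_\ell$ would have both $\ell\geq0$ and $\ell<0$, so there are no such maps. Let $E\in\cA$. Since $E$ has finite length, $\ell$ takes finitely many values on its subobjects. Among the subobjects on which $\ell$ is largest, choose one, say $T$, that is maximal for inclusion. Then $T\in\cT_\ell$ and $E/T\in\cF_\ell$. This gives the torsion pair, and the tilted heart exists by \cite{HRS}. Each of its objects is an extension of an object of $\cT_\ell$ by an object of $\cF_\ell[1]$, and $\ell$ is non-negative on both.
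\end{proof}

\subsection{Construction of the skew field}

\begin{proposition}\label{prop:skew-field}
Let $\ell$ be a non-negative additive function on an essentially small $\CC$-linear abelian category $\cB$. Then there exist a skew field $D$ and an exact $\CC$-linear functor $\Phi\colon\cB\to\vect_D$ such that
\[\dim_D\Phi(E)=\ell(E)\]
for all $E\in\cB$.
\end{proposition}

\begin{proof}
Let $\cC$ be a small skeleton of the category $\overline\cB$ in Lemma \ref{lem:quotient}. It suffices to construct $\Phi$ on $\cC$. We will map $\cC$ to an abelian category in which every $E\in\cC$ becomes a sum of $\ell(E)$ copies of one simple object.

\medskip
\noindent\textbf{Step 1.} We adjoin a new object to $\cC$.

Consider the left exact functor from $\cC$ to $\CC$-vector spaces given by
\[\Gamma(Y)\coloneqq\bigoplus_{E\in\cC}\Hom_{\cC}(E,Y)^{\oplus\ell(E)}.\]
Let $\cC'$ be the category of triples $(W,Y,\varphi)$, where $W$ is a finite-dimensional $\CC$-vector space, $Y\in\cC$, and $\varphi\colon W\to\Gamma(Y)$ is linear. A morphism is a pair of maps $W_1\to W_2$ and $Y_1\to Y_2$ compatible with $\varphi_1$ and $\varphi_2$. Since $\Gamma$ is left exact, $\cC'$ is abelian, with kernels and cokernels computed componentwise. In particular, $\cC'$ has finite length. Define
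\[\ell'(W,Y,\varphi)\coloneqq\dim_\CC W-\ell(Y).\]
Let $\cB'=\langle\cF_{\ell'}[1],\cT_{\ell'}\rangle\subset\Db(\cC')$ be the heart given by Lemma \ref{lem:tilt}. Let $\overline{\cB'}$ be its quotient by the objects with $\ell'=0$.

The object $\mathsf S\coloneqq(\CC,0,0)$ lies in $\cT_{\ell'}$ and has $\ell'(\mathsf S)=1$. By Lemma \ref{lem:quotient}, it is simple in $\overline{\cB'}$. Hence
\[D\coloneqq\End_{\overline{\cB'}}(\mathsf S)\]
is a skew field. Since $\ell$ is positive on non-zero objects of $\cC$, we have $(0,Y,0)\in\cF_{\ell'}$ for all $Y\in\cC$. Therefore
\[\iota\colon\cC\to\cB',\qquad Y\mapsto(0,Y,0)[1]\]
is a well-defined exact functor.

\medskip
\noindent\textbf{Step 2.} We claim that $\iota(E)\cong \mathsf S^{\oplus\ell(E)}$ in $\overline{\cB'}$ for every $E\in\cC$.

Set $n=\ell(E)$ and $G\coloneqq(\CC^n,E,\varphi)$, where $\varphi$ sends the $i$-th basis vector to $\mathrm{id}_E$ in the $i$-th copy of $\Hom(E,E)$ inside $\Gamma(E)$. Consider a subobject of $G$ with components $W\subset\CC^n$ and $Y\subset E$. If $W=0$, then $\ell'\leq0$ on this subobject. If $W\neq0$, the condition $\varphi(W)\subset\Gamma(Y)$ implies that a non-zero multiple of $\mathrm{id}_E$ factors through $Y$. So $Y=E$, and the value of $\ell'$ is $\dim W-n\leq0$. As $\ell'(G)=0$, it follows that $\ell'\geq0$ on every quotient of $G$, i.e.~$G\in\cT_{\ell'}$.

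The exact sequence $0\to(0,E,0)\to G\to\mathsf S^{\oplus n}\to0$ in $\cC'$ gives an exact triangle
\[G\to\mathsf S^{\oplus n}\to\iota(E)\]
with all three terms in $\cB'$. It is thus a short exact sequence in $\cB'$. Since $G$ becomes zero in $\overline{\cB'}$, the claim follows.

\medskip
\noindent\textbf{Step 3.} We define
\[\Phi(E)\coloneqq\Hom_{\overline{\cB'}}(\mathsf S,\iota(E)).\]
By Step 2, this is a right $D$-vector space of dimension $\ell(E)$. A short exact sequence in $\cC$ is sent by $\iota$ to a short exact sequence in $\overline{\cB'}$ with semisimple middle term. Such a sequence splits, so $\Phi$ is exact.
\end{proof}

\subsection{A cohomological criterion for semistability}

To turn the functor $\Phi$ into an object on $X$, we use two facts about a compactly generated triangulated category.
\begin{itemize}
\item Every homological functor $\Psi$ from the compact objects to a module category extends to a homological functor $\widetilde\Psi$ that preserves coproducts. Moreover, $\widetilde\Psi(G)$ is the sum of the images of $\Psi(E)$ over all maps $E\to G$ from compact objects \cite[Section 2]{Kr1}.
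\item Every contravariant cohomological functor to abelian groups that sends coproducts to products is representable \cite[Theorem 3.1]{Ne}.
\end{itemize}

\begin{lemma}\label{lem:represent}
Let $X$ be a smooth projective variety and $\Phi^0\colon\Db(X)\to\vect_D$ a $\CC$-linear homological functor. Then there is a $D$-object $U$ on $X$ with natural $D$-linear isomorphisms $\Phi^0(E)\cong\rH^0(X,E\otimes U)$.
\end{lemma}

\begin{proof}
Write $(-)^*=\Hom_D(-,D)$. This functor is exact and exchanges left and right $D$-vector spaces. The covariant functor $\Psi(E)\coloneqq\Phi^0(E^\vee)^*$ is homological. Let $\widetilde\Psi$ be its extension to $\Dqc(X)$, which is $\CC$-linear by the description of $\widetilde\Psi(G)$ above. Then $\widetilde\Psi(-)^*$ is cohomological and sends coproducts to products, so it is represented by an object $U$. By Yoneda's lemma, the right action of $D$ on this functor makes $U$ a $D$-object. For $E\in\Db(X)$, we obtain
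\[\rH^0(X,E\otimes U)\cong\Hom(E^\vee,U)\cong\Psi(E^\vee)^*\cong\Phi^0(E)^{**}\cong\Phi^0(E),\]
where the last isomorphism holds because $\Phi^0(E)$ is finite-dimensional.
\end{proof}

\begin{theorem}\label{thm:faltings}
Let $X$ be a smooth projective variety and $\sigma=(Z,\cP)$ a stability condition on $\Db(X)$. Let $\phi\in\RR$ and $c>0$ be such that
\[\ell\coloneqq c\cdot\Im(e^{-\ii\pi\phi}Z)\]
takes integer values. Then there exist a skew field $D$ and a $D$-object $U$ on $X$ with the following property. If $E\in\Db(X)$ has HN factors $E_1,\dots,E_m$ of phases $\phi_1>\dots>\phi_m$, then
\begin{equation}\label{eq:hi}
h^i_D(E\otimes U)=\sum_{j\colon\phi\leq\phi_j+i<\phi+1}|\ell(E_j)|
\end{equation}
for all $i\in\ZZ$. In particular,
\begin{enumerate}[(a)]
\item $\chi_D(E\otimes U)=\ell(E)$, and
\item $\rH^*(X,E\otimes U)=0$ if and only if $\phi_j\in\phi+\ZZ$ for all $j$.
\end{enumerate}
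\end{theorem}

\begin{proof}
For $0\neq E\in\cP(\psi)$, we have $\ell(E)=c|Z(E)|\sin(\pi(\psi-\phi))$. Hence $\ell$ is non-negative on the heart $\cB\coloneqq\cP[\phi,\phi+1)$. Let $\Phi\colon\cB\to\vect_D$ be given by Proposition \ref{prop:skew-field}, and let $U$ be obtained by applying Lemma \ref{lem:represent} to $\Phi\circ\cH^0_\cB$. Then
\[h^i_D(E\otimes U)=\ell(\cH^i_\cB(E)).\]
The HN factors of $\cH^i_\cB(E)$ are the objects $E_j[i]$ with $\phi\leq\phi_j+i<\phi+1$, which gives \eqref{eq:hi}. Part (a) follows from the additivity of $\ell$. Part (b) holds because $\ell(E_j)=0$ exactly when $\phi_j\in\phi+\ZZ$.
\end{proof}

\begin{remark}
Assume that $Z$ is defined over $\QQ[\ii]$ and that there is an object $0\neq E_0\in\cP(\phi)$. Then $|Z(E_0)|\cdot\Im(e^{-\ii\pi\phi}Z)=\Im(\overline{Z(E_0)}Z)$ takes rational values with bounded denominators. So a constant $c$ as above exists, and Theorem \ref{thm:intro-3} follows.
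\end{remark}

\section{Stability of line bundles on surfaces}\label{sec:line}

In this section, we find the stability condition to which Theorem \ref{thm:faltings} will be applied. In order to treat singular surfaces through their resolutions, we allow $H$ to be only nef and big.

\begin{Setup}\label{setup}
Let $X$ be a smooth projective surface and $H$ a nef divisor with $d\coloneqq H^2>0$. Fix an ample divisor $A$ with
\begin{equation}\label{eq:A}
(A.H)^2\leq2dA^2.
\end{equation}
For instance, we can take $A=mH+A_0$ with $A_0$ ample and $m\gg0$. Set $B\coloneqq-\frac32H$ and
\begin{equation}\label{eq:ell}
\ell_H\coloneqq2\ch_2^B-\frac d4\ch_0=2\ch_2+3H.\ch_1+2d\,\ch_0.
\end{equation}
Let $\sigma_H=(Z,\cP)$ be the stability condition in Theorem \ref{thm:surface-stab} with $w=d/4$. Thus $Z=-\ell_H+\ii\deg$, and its heart is $\cA\coloneqq\cA^{A,B}$.
\end{Setup}

For $t\in\ZZ$, we have
\begin{equation}\label{eq:line-values}
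\ell_H(\cO_X(tH))=d(t+1)(t+2),\qquad\deg(\cO_X(tH))=\left(t+\tfrac32\right)A.H.
\end{equation}
Since $A.H>0$, it follows that $\cO_X(tH)\in\cA$ for $t\geq-1$ and $\cO_X(tH)[1]\in\cA$ for $t\leq-2$.

We need two estimates, one for sheaves of higher rank and one for sheaves of rank one.

\begin{lemma}\label{lem:higher-rank}
Let $F$ be a torsion-free sheaf in $\cT^{A,B}$ or in $\cF^{A,B}$. If $\rk(F)\geq2$ and $|\deg(F)|\leq\frac12A.H$, then $\ell_H(F)\leq0$.
\end{lemma}

\begin{proof}
Let $F_1,\dots,F_m$ be the slope HN factors of $F$. By \eqref{eq:bogomolov} and the Hodge index theorem,
\[2\ch_2^B(F_i)\leq\frac{\ch_1^B(F_i)^2}{\rk(F_i)}\leq\frac{\deg(F_i)^2}{\rk(F_i)A^2}\leq\frac{\deg(F_i)^2}{A^2}.\]
The numbers $\deg(F_i)$ are either all positive or all non-positive, so $\sum_i\deg(F_i)^2\leq\deg(F)^2$. Using \eqref{eq:A}, we get
\[\ell_H(F)\leq\frac{(A.H)^2}{4A^2}-\frac d4\rk(F)\leq\frac d2-\frac d2=0.\qedhere\]
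\end{proof}

\begin{lemma}\label{lem:rank-one}
Let $C$ be an effective divisor, possibly zero, and set $\eta\coloneqq\frac12H-C$. If $\eta.A\geq0$, then $\eta^2\leq d/4$.
\end{lemma}

\begin{proof}
Suppose that $\eta^2>d/4$. As $\eta.A\geq 0$, the class $\eta$ lies in the component of the positive cone that contains $A$, and so does $H$. The Hodge index theorem then gives $\eta.H\geq(\eta^2d)^{1/2}>d/2$. But $H$ is nef, so $\eta.H=d/2-C.H\leq d/2$, a contradiction.
\end{proof}

When $A$ is proportional to $H$, the next statement is well known; see \cite{AB,AM} for the stability of line bundles on surfaces.

\begin{proposition}\label{prop:line}
In Setup \ref{setup}, the objects $\cO_X(-H)$ and $\cO_X(-2H)[1]$ are $\sigma_H$-semistable of phase $\frac12$.
\end{proposition}

\begin{proof}
By \eqref{eq:line-values}, both objects lie in $\cA$ and have central charge $\frac{\ii}{2}A.H$. A non-zero object of $\cA$ has phase at most $\frac12$ if $\ell_H\leq0$, and phase at least $\frac12$ if $\ell_H\geq0$.

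\medskip
\noindent\textbf{Step 1.} Let $0\neq F\subset\cO_X(-H)$ be a subobject in $\cA$ with quotient $Q$. We show that $\ell_H(F)\leq0$.

Taking cohomology sheaves, we see that $F$ is a sheaf in $\cT^{A,B}$ and that there is an exact sequence
\[0\to\cH^{-1}(Q)\to F\to\cO_X(-H).\]
Since $\cH^{-1}(Q)$ is torsion-free, so is $F$. As $\deg$ is non-negative on $\cA$, we have $0\leq\deg(F)\leq\frac12A.H$. If $\rk(F)\geq2$, we conclude by Lemma \ref{lem:higher-rank}.

If $\rk(F)=1$, the non-zero map $F\to\cO_X(-H)$ is injective as a map of sheaves. So $F\cong\cI_T(-H-C)$ for an effective divisor $C$ and a finite subscheme $T$. Then $\ch_1^B(F)=\eta\coloneqq\frac12H-C$ and $\eta.A=\deg(F)\geq0$. By Lemma \ref{lem:rank-one},
\[\ell_H(F)=\eta^2-2\,\mathrm{length}(T)-\frac d4\leq0.\]

\medskip
\noindent\textbf{Step 2.} Let $\cO_X(-2H)[1]\twoheadrightarrow Q$ be a non-zero quotient in $\cA$. We show that $\ell_H(Q)\geq0$.

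We have $\cH^0(Q)=0$, so $Q=G[1]$ for a sheaf $G\in\cF^{A,B}$ with $0\leq-\deg(G)\leq\frac12A.H$. We must prove $\ell_H(G)\leq0$. If $\rk(G)\geq2$, this is again Lemma \ref{lem:higher-rank}.

If $\rk(G)=1$, the non-zero map $\cO_X(-2H)\to G$ shows that $G\cong\cI_T(-2H+C)$, with $C$ effective and $T$ finite. Now $\ch_1^B(G)=-\eta$, where $\eta=\frac12H-C$ and $\eta.A=-\deg(G)\geq0$. Hence $\ell_H(G)\leq\eta^2-d/4\leq0$ by Lemma \ref{lem:rank-one}.
\end{proof}

\section{Ulrich sheaves and Cohen--Macaulay modules}\label{sec:ulrich}

In this section, we combine Theorem \ref{thm:faltings} with Proposition \ref{prop:line} to prove Theorems \ref{thm:intro-1} and \ref{thm:intro-2}.

\subsection{Existence of Ulrich sheaves}

\begin{proposition}\label{prop:main}
Let $X$ be a smooth projective surface and $H$ a basepoint-free divisor with $d=H^2>0$. Let $r=2$, or let $r=1$ and assume that $(K_X+H).C$ is even for every divisor $C$. Then there exist a skew field $D$ and a $D$-object $U$ on $X$ such that
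\begin{enumerate}[(a)]
\item $\chi_D(E\otimes U)=\frac r2\ell_H(E)$ for all $E\in\Db(X)$,
\item $\rH^*(X,U(-H))=\rH^*(X,U(-2H))=0$,
\item for each closed point $x\in X$, the space $\rH^*(X,\cO_x\otimes U)$ is concentrated in degree zero and has dimension $r$ over $D$, and
\item $R\pi_*U\cong\cO_{\PP^2}\otimes_\CC D^{\oplus rd}$ as $D$-objects, for every morphism $\pi\colon X\to\PP^2$ with $\pi^*\cO(1)=\cO_X(H)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:ell}, we have
\[\ell_H(E)=c_1(E)^2-2c_2(E)+3H.c_1(E)+2d\rk(E)\in\ZZ.\]
Since $c_1(E)^2\equiv K_X.c_1(E)\pmod 2$, this integer is congruent to $(K_X+H).c_1(E)$ modulo $2$. So $\frac r2\ell_H$ takes integer values in both cases. Moreover, the central charge of $\sigma_H$ satisfies $\Im(e^{-\ii\pi/2}Z)=\ell_H$. We can therefore apply Theorem \ref{thm:faltings} to $\sigma_H$ with $\phi=\frac12$ and $c=\frac r2$, which gives $D$ and $U$.

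Part (a) is Theorem \ref{thm:faltings}(a). Part (b) follows from Theorem \ref{thm:faltings}(b) and Proposition \ref{prop:line}. The sheaf $\cO_x\in\cA$ has $Z(\cO_x)=-2$, so it lies in $\cP(1)$, and (c) follows from \eqref{eq:hi}.

It remains to prove (d). If $E\in\cA=\cP(0,1]$, then \eqref{eq:hi} shows that $\rH^i(X,E\otimes U)=0$ for $i\notin\{0,1\}$. Taking $E=\cO_X$ and $E=\cO_X(-3H)[1]$, we find
\[\rH^i(X,U)=0\ \text{ for }i\notin\{0,1\},\qquad\rH^3(X,U(-3H))=0.\]
Set $V\coloneqq R\pi_*U$. By the projection formula, $\rH^i(\PP^2,V(t))=\rH^i(X,U(tH))$ for all $i$ and $t$. By (b), we may apply Lemma \ref{lem:plane}(a), which gives $\rH^1(X,U)\cong\rH^3(X,U(-3H))=0$. Hence $\rH^*(X,U)$ is concentrated in degree zero, and its dimension is $\frac r2\ell_H(\cO_X)=rd$. Now (d) follows from Lemma \ref{lem:plane}(b).
\end{proof}

\begin{theorem}\label{thm:ulrich}
Let $X$ be an integral projective surface and $H$ an ample basepoint-free Cartier divisor with $H^2=d$. Then there exist a skew field $D$ and an Ulrich $D$-sheaf $U$ of rank two on $(X,H)$. Moreover, $\pi_*U\cong\cO_{\PP^2}\otimes_\CC D^{\oplus2d}$ for every finite morphism $\pi\colon X\to\PP^2$ with $\pi^*\cO(1)=\cO_X(H)$.
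\end{theorem}

\begin{proof}
Let $\rho\colon\widetilde X\to X$ be a resolution of singularities. Let $\widetilde U$ be the $D$-object given by Proposition \ref{prop:main} for $(\widetilde X,\rho^*H)$ and $r=2$, and set $U\coloneqq R\rho_*\widetilde U$. Three general sections of $\cO_X(H)$ define a finite morphism $\pi$ as in the statement. For any such morphism,
\[R\pi_*U=R(\pi\circ\rho)_*\widetilde U\cong\cO_{\PP^2}\otimes_\CC D^{\oplus2d}.\]
Since $\pi$ is affine, $\pi_*$ is exact and faithful on quasi-coherent sheaves. Thus $U$ is a sheaf. It is locally finitely generated over $\cO_{\PP^2}\otimes_\CC D$, hence over $\cO_X\otimes_\CC D$. The Ulrich property and the equality $h^0_D(U)=2d$ follow from the projection formula.
\end{proof}

\subsection{Smooth surfaces}

A maximal Cohen--Macaulay sheaf on a smooth variety is locally free. The next lemma is the corresponding statement over $D$. We write $R_D\coloneqq R\otimes_\CC D$.

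\begin{lemma}\label{lem:projective}
Let $S\to R$ be a finite flat homomorphism of smooth $\CC$-algebras. If a right $R_D$-module $M$ is free of finite rank over $S_D$, then it is projective over $R_D$.
\end{lemma}

\begin{proof}
The ring $R_D$ is Noetherian by Hilbert's basis theorem, and $M$ is finitely generated. Since $R$ is smooth, the diagonal module $R$ has a finite projective resolution over $R\otimes_\CC R$. This resolution splits over either factor, so it stays exact after tensoring with $M$ over the second factor. We obtain a finite resolution of $M$ by direct summands of sums of copies of $R\otimes_\CC M$, where $R$ acts on the first factor and $D$ on the second. The module $R\otimes_\CC M$ is free over $R_D$, because $M$ has a $D$-basis. So the projective dimension $p$ of $M$ is finite.

Set $\omega\coloneqq\Hom_S(R,S)$. As $R$ is finite projective over $S$, we have $\omega\otimes_\CC D=\Hom_{S_D}(R_D,S_D)$ and
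\[\Ext^i_{R_D}(M,\omega\otimes_\CC D)\cong\Ext^i_{S_D}(M,S_D)=0\]
for $i>0$. The $R$-module $\omega$ is invertible since $R$ and $S$ are smooth. Thus $R$ is a direct summand of a finite sum of copies of $\omega$, and $\Ext^i_{R_D}(M,R_D)=0$ for $i>0$. On the other hand, a non-zero finitely generated module of finite projective dimension $p$ over a Noetherian ring satisfies $\Ext^p_{R_D}(M,R_D)\neq0$. Therefore $M$ is projective.
\end{proof}

\begin{theorem}\label{thm:smooth}
Let $X$ be a smooth projective surface and $H$ an ample basepoint-free divisor. Let $r=2$, or let $r=1$ and assume that $(K_X+H).C$ is even for every divisor $C$. Then there exist a skew field $D$ and an Ulrich $D$-sheaf $U$ of rank $r$ which is a vector bundle. Its fibers at closed points have dimension $r$ over $D$, and
\[c_1(U)=\frac r2(K_X+3H),\qquad\Delta(U)=\frac{r^2}4\left(H^2-\tau(X)\right).\]
\end{theorem}

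\begin{proof}
Take $U$ from Proposition \ref{prop:main}. As in the proof of Theorem \ref{thm:ulrich}, it is an Ulrich $D$-sheaf of rank $r$. A finite morphism $\pi\colon X\to\PP^2$ is flat, so Lemma \ref{lem:projective} applies over each affine open subset of $\PP^2$ and shows that $U$ is a vector bundle. The statement about fibers is Proposition \ref{prop:main}(c).

By Proposition \ref{prop:main}(a) and \eqref{eq:ell}, we have $\ch(U)\cdot\td(X)=\frac r2(2,3H,2H^2)$. Since $\td(X)=(1,-\frac12K_X,\chi(\cO_X))$, this gives
\[\ch(U)=\frac r2\left(2,\ K_X+3H,\ 2H^2+\tfrac12K_X.(K_X+3H)-2\chi(\cO_X)\right).\]
Hence
\[\frac4{r^2}\Delta(U)=(K_X+3H)^2-8H^2-2K_X.(K_X+3H)+8\chi(\cO_X)=H^2-\tau(X).\qedhere\]
\end{proof}

Noncommutative scalars cannot be avoided in this theorem.

\begin{corollary}\label{cor:infinite}
If $H^2<\tau(X)$, then every skew field $D$ as in Theorem \ref{thm:smooth} has infinite dimension over its center.
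\end{corollary}

\begin{proof}
Suppose that $D$ has finite dimension over its center $L$. Then $U$ is an Ulrich bundle in the usual sense on $X\times_\CC\Spec L$, and it remains so after base change to an algebraic closure of $L$. But by \cite[Theorem 1.1]{An2}, over any algebraically closed field of characteristic zero, the existence of a non-zero vector bundle $E$ with $\rH^1(E(tH))=0$ for all $t\in\ZZ$ implies $H^2\geq\tau(X)$.
\end{proof}

\subsection{Small Cohen--Macaulay modules}

\begin{theorem}\label{thm:mcm}
Let $R=\bigoplus_{t\geq0}R_t$ be a finitely generated graded algebra of dimension three with $R_0=\CC$, and let $x_1,x_2,x_3$ be a homogeneous system of parameters. Then there exist a skew field $D$ and a graded right $R_D$-module $M$ that is free of finite rank $N\geq1$ over $D[x_1,x_2,x_3]$. Consequently, there is a homomorphism of $\CC[[x_1,x_2,x_3]]$-algebras
\[\widehat R\to\Mat_N(D[[x_1,x_2,x_3]]).\]
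\end{theorem}

\begin{proof}
Set $S\coloneqq\CC[x_1,x_2,x_3]\subset R$ and $a_i\coloneqq\deg x_i$. Embed $S$ in the standard graded polynomial ring $S'\coloneqq\CC[y_1,y_2,y_3]$ by $x_i\mapsto y_i^{a_i}$. The graded ring $R\otimes_SS'$ has dimension three and is finite over $S'$. Let $R'$ be its quotient by a minimal prime of dimension three. Minimal primes are homogeneous, so $R'$ is a graded domain, finite over $S'$, with a graded homomorphism $R\to R'$.

Then $X\coloneqq\Proj R'$ is an integral projective surface with a finite morphism $\pi\colon X\to\PP^2=\Proj S'$. Set $\cO_X(H)\coloneqq\pi^*\cO(1)$. Since the elements $y_i$ have degree one and have no common zero on $X$, there is a natural homomorphism of graded rings $R'\to\bigoplus_{t\geq0}\rH^0(X,\cO_X(tH))$. Take $D$ and $U$ from Theorem \ref{thm:ulrich}, and set
\[M\coloneqq\bigoplus_{t\geq0}\rH^0(X,U(tH)).\]
This is a graded $R'_D$-module, hence a graded $R_D$-module. The description of $\pi_*U$ shows that $M\cong(S'_D)^{\oplus2H^2}$ over $S'_D$. Therefore $M$ is free over $S_D$ on a homogeneous basis with $N=2a_1a_2a_3H^2$ elements.

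Finally, $\widehat R=\prod_tR_t$ acts on $\prod_tM_t\cong D[[x_1,x_2,x_3]]^{\oplus N}$ by $D[[x_1,x_2,x_3]]$-linear maps. This gives the last statement.
\end{proof}

\subsection{Examples}

We end with two examples in which the rank can be taken to be one.

\begin{example}\label{ex:quadrangle}
Let $X$ be the Hirzebruch--Kummer surface of exponent $7$ attached to the complete quadrangle, with the ample basepoint-free divisor $H$ from \cite[Section 7.2]{An1}. It satisfies
\[K_X\sim5H,\qquad H^2=5\cdot7^3,\qquad\tau(X)=13\cdot7^3;\]
see \cite[Corollary 4.3]{An2} and \cite[Section 4]{An3}. As $\tau(X)>2H^2$, the completed section ring of $(X,H)$ has no small Cohen--Macaulay module by \cite[Theorem 1.2]{OAI}. However, $K_X+H\sim6H$ is divisible by two. So Theorem \ref{thm:smooth} gives an Ulrich bundle $U$ of rank one over a skew field, with
\[c_1(U)=4H,\qquad\Delta(U)=-2\cdot7^3=-686.\]
\end{example}

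\begin{example}
Let $X=\{f=0\}\subset\PP^3$ be a smooth surface of odd degree $e$, with coordinates chosen so that $(0:0:0:1)\notin X$. Here $K_X+H=(e-3)H$ is divisible by two, so Proposition \ref{prop:main} applies with $r=1$. Let $\pi$ be the projection from $(0:0:0:1)$. Multiplication by $x_3$ on $\pi_*U\cong\cO_{\PP^2}\otimes_\CC D^{\oplus e}$ is given by a matrix of linear forms. We obtain matrices $\Theta_0,\Theta_1,\Theta_2\in\Mat_e(D)$ with
\[f(x_0,x_1,x_2,\ x_0\Theta_0+x_1\Theta_1+x_2\Theta_2)=0.\]
Matrices of this size over $\CC$ would define an Ulrich line bundle on $X$. For very general $X$ of degree $e\geq5$ there is none, since $\mathrm{Pic}(X)=\ZZ H$ by the Noether--Lefschetz theorem.
\end{example}

\end{document}
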